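\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\nv}{\nabla^{\mathrm v}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{An Inverse Problem for the Einstein--Vlasov System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a self-gravitating collisionless gas on an unknown globally hyperbolic spacetime. Observers near a timelike path from $x^-$ to $x^+$ stir the gas, conserving particle number and four-momentum, and count the particles that pass them. We show that these measurements determine the spacetime in $I^+(x^-)\cap I^-(x^+)$ up to an isometry. They also determine the full particle distribution over this set, including the particles that never come near the observers. Apart from smoothness and decay in momentum, we assume only that the distribution seen by the observers is nowhere locally constant. The proof uses just the first linearization of the measurements. The same method recovers a time-dependent metric from local measurements for the linear radiative transfer equation.
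\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we ask whether a spacetime, and the gas that curves it, can be recovered from experiments made near one world line. For a gas that does not gravitate, a question of this kind was answered by Balehowsky, Kujanp\"a\"a, Lassas and Liimatainen \cite{BKLL}. They inject particles into a fixed, empty spacetime and recover the metric from the light produced in collisions. In general relativity the metric is generated by the gas, and so it changes with each experiment. Sources must conserve energy and momentum, and the gas already present is one of the unknowns. Moreover, the standard kinetic model of galaxies and of dark matter has no collisions at all. We solve the inverse problem for this model.

Let $(M,g)$ be a time-oriented $4$-dimensional Lorentzian manifold of signature $(-,+,+,+)$. We denote by $\PP M$ the bundle of future-directed unit timelike vectors, by $dp$ the volume form of its fibres, and by $\XX$ the geodesic vector field. The \emph{Einstein--Vlasov system} with a source $F$ and a fixed cosmological constant $\Lambda$ is
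\begin{equation}\label{EV}
\operatorname{Ein}(g)+\Lambda g=\int_{\PP_xM}f\,p\otimes p\,dp,\qquad \XX f=F .
\end{equation}
We call $F$ \emph{conservative} if
\begin{equation}\label{cons}
\int_{\PP_xM}F\,dp=0\quad\text{and}\quad\int_{\PP_xM}F\,p\,dp=0\qquad\text{for all }x .
\end{equation}
The second condition is forced by the Bianchi identity, and the first says that no particles are created. Thus a conservative source only redistributes velocities.

\begin{definition}[Backgrounds]
A \emph{background} is a smooth solution $(M,g,f)$ of \eqref{EV} with $F=0$ such that $(M,g)$ is globally hyperbolic and $f\ge0$ is rapidly decreasing. The latter means that, in local orthonormal frames, $f$ and its $x$-derivatives are Schwartz functions of the spatial momentum, locally uniformly in $x$.
\end{definition}

We now describe the measurements. Let $V\subset M$ be open and relatively compact. The observers are future-directed timelike curves $\mu_a:[-1,1]\to V$, with $a$ in a closed ball of $\R^3$ centred at $0$, such that $(s,a)\mapsto\mu_a(s)$ is an embedding. They carry parallel orthonormal frames $e_0,\dots,e_3$, smooth in $a$ and with $e_0$ future-directed. We write $\dot\mu_a=\theta^\alpha(s,a)e_\alpha$. Put $\mu=\mu_0$, fix $-1<s^-<s^+<1$, and let
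\[
x^\pm=\mu(s^\pm),\qquad W=I^+(x^-)\cap I^-(x^+).
\]
We assume that $\mu_a(-1)\ll x^-$ for all $a$, which holds if the tube of observers is thin. Sources and detectors are placed in an open set $U\subset W$ that lies in this tube and contains $\mu((s^-,s^+))$. The set $U$ may be arbitrarily thin.

To each small conservative $F\in C_c^\infty(\PP U)$, Theorem~\ref{direct} below associates an \emph{experiment}. This is a solution $(g',f',F')$ of \eqref{EV} that equals the background outside the future of the source. Here $F'$ is $F$ transferred to the mass shell of $g'$. The observers do not know where they are in $M$. They start as before and follow the same instructions, that is, they solve
\begin{equation}\label{obs}
\dot\mu'_a=\theta^\alpha(s,a)e'_\alpha,\qquad \nabla'_{\dot\mu'_a}e'_\alpha=0
\end{equation}
in the metric $g'$, with unchanged data at $s=-1$. Let $\Psi(\mu_a(s),v^\alpha e_\alpha)=(\mu_a'(s),v^\alpha e_\alpha')$. The \emph{record} of the experiment is the pair of functions on $\PP U$
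\[
\mathcal M(F)=(F'\circ\Psi,\ f'\circ\Psi).
\]
It does not depend on the gauge in which \eqref{EV} is solved. It consists of the source and the particle counts, and the perturbed metric is not measured.

We say that two backgrounds have a \emph{common laboratory} if they contain a common set $V$ on which the metrics, the observers and their frames agree, and $U\subset W_1\cap W_2$. Our main result is the following.

\begin{theorem}\label{main}
Let $(M_j,g_j,f_j)$, $j=1,2$, be backgrounds with a common laboratory, and assume that
\begin{equation}\label{ND}
df_1\neq0\quad\text{on a dense subset of }\PP U .
\end{equation}
Suppose that all weak experiments on $M_1$ can be reproduced on $M_2$: for each conservative $F\in C_c^\infty(\PP U)$ there are conservative $F_\eps\to0$ in $C_c^\infty(\PP U)$ such that $\mathcal M_1(\eps F)=\mathcal M_2(F_\eps)$ for all small $\eps>0$. Then there is a $C^\infty$-diffeomorphism $\II:W_1\to W_2$, equal to the identity on $U$, such that
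\[
\II^*g_2=g_1\ \text{ on }W_1\qquad\text{and}\qquad f_2\circ d\II=f_1\ \text{ on }\PP W_1 .
\]
\end{theorem}

The observers can check \eqref{ND} themselves. It holds, for example, for a Friedmann universe filled with a gas having a Maxwell--J\"uttner distribution at some time. There is no assumption on symmetry, smallness, curvature or conjugate points. Note that the Einstein equations express only the second moments of $f$ in terms of $g$, and that the particles which miss $U$ are never counted. Their distribution is nevertheless determined.

The derivative of $\mathcal M$ at $F=0$ has the form $F\mapsto(F,\Phi^LF)$. We call $\Phi^L$ the \emph{linearized source-to-solution map}. Theorem~\ref{main} is a consequence of the following result for a linear system.

\begin{theorem}\label{linear}
Let two backgrounds have a common laboratory and assume \eqref{ND}. If $f_1=f_2$ on $\PP U$ and $\Phi_1^LF=\Phi_2^LF$ for all conservative $F\in C_c^\infty(\PP U)$, then the conclusion of Theorem~\ref{main} holds.
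\end{theorem}

By causality, $\Phi^L$ does not depend on the background outside $W$, so this region is optimal.

In \cite[Section 1.1]{BKLL}, the recovery of a metric from local measurements for the radiative transfer equation is listed as open, even for time-independent metrics. Our method settles this for massive particles and positive scattering kernels. Consider
\begin{equation}\label{RTE}
\XX u(x,q)+\nu(x,q)u(x,q)=\int_{\PP_xM}k(x,q,p)u(x,p)\,dp+F(x,q),
\end{equation}
with $u=0$ in the past. Here $\nu\ge0$ and $k>0$ are smooth, and $k$ is rapidly decreasing in $(q,p)$.

\begin{theorem}\label{rte}
Let $(M_j,g_j)$, $j=1,2$, be globally hyperbolic with a common laboratory, and let $\nu_j,k_j$ be as above. If the solutions of \eqref{RTE} on $M_1$ and $M_2$ agree on $\PP U$ for every $F\in C_c^\infty(\PP U)$, then there is an isometry $W_1\to W_2$ equal to the identity on $U$.
\end{theorem}

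Inverse problems of this type on Lorentzian manifolds originate in the work of Kurylev, Lassas and Uhlmann \cite{KLU} on semilinear waves. For the Einstein--scalar field equations, Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} recovered the conformal class of the metric in $W$, and the metric itself in vacuum regions. Our notion of a record is modelled on their data set. Uhlmann and Wang \cite{UW} recovered the metric under a microlocal linearization stability condition, with applications to scalar and electromagnetic fields; see also \cite{LUW}. These works rely on the nonlinear interaction of waves, and the linearized problem is left open in \cite{KLOU}. For linear wave equations with time-dependent metrics we refer to \cite{AFO,ORS}. We know of no earlier uniqueness result of this kind for the Einstein equations with kinetic matter.

For kinetic equations in a known geometry, the separation of ballistic, singly scattered and multiply scattered particles is a classical tool \cite{CS,McD}. Collision kernels of nonlinear Boltzmann equations were recovered in \cite{LUY,LO,LL}. Manifolds with boundary were recovered from broken or intersecting geodesics in \cite{KLU10,Lar,Mey}, where the data include lengths or travel times. Our Theorem~\ref{geom} uses neither, and its data are local.

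We do not treat collisions in the coupled system, and we prove no stability estimate. Condition \eqref{ND} excludes a gas whose momenta at the observers are bounded.

\subsection{Theorem \ref{main} proof summary}
We send out a thin beam whose density oscillates rapidly in phase space. Its velocity averages are negligible except at isolated points, where the oscillation becomes purely spatial. At such a \emph{focus} the beam creates a gravitational field with a spacelike wave vector. This field does not propagate. It does, however, deflect the background particles that cross the focus, and some of them later reach $U$. This is the gravitational wake familiar from dynamical friction \cite{Cha}.

We compute the leading term of this signal. The contributions of different foci cannot cancel, because gravity is attractive. Hence the data tell us which geodesics leaving $U$ meet which geodesics entering $U$. We then prove that this relation determines $(W,g)$.

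Finally, a term of lower order in the signal describes how the whole gas at the focus responds to the field. It gives a Fourier transform of $f(w,\cdot)$ for an open set of wave vectors. The response is retarded, so this transform is the boundary value of a holomorphic function, as in the Kramers--Kronig relations. An open set of wave vectors is therefore enough.

\textbf{Paper outline.} Section~\ref{s:prelim} fixes notation. In Section~\ref{s:model} we linearize the system and reduce Theorem~\ref{main} to Theorem~\ref{linear}. Section~\ref{s:micro} analyses the interaction of beams. Theorem~\ref{linear} is proved in Section~\ref{s:proof} and Theorem~\ref{rte} in Section~\ref{s:rte}. The direct problem is treated in Appendix~\ref{s:app}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We identify vectors and covectors by $g$ and write $\xi\cdot p=g(\xi,p)$. The projection $\PP M\to M$ is $\pi$. For $z\in\PP M$, the inextendible geodesic with initial data $z$ is $\gamma_z$, and $\varphi_s(z)=\dot\gamma_z(s)$. The flow $\varphi_s$ preserves $dx\,dp$. The brackets $\langle\cdot,\cdot\rangle$ denote bilinear integral pairings, and $Q^t$ is the transpose of $Q$. The horizontal and vertical gradients of $f$ are $\nabla^{\mathrm h}f$ and $\nv f$. We fix a smooth temporal function $t$ with Cauchy level sets \cite{BS} such that $\overline V\cup\overline W\subset\{0<t<T\}$, and put $M_\tau=\{t<\tau\}$.

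We use the following facts about globally hyperbolic manifolds \cite{BEE,ON}. The causal relation is closed, and the interior of $J^+(x)$ is $I^+(x)$. Points have arbitrarily small causally convex neighbourhoods. A causal curve from $x$ to $y\notin I^+(x)$ is a null pregeodesic. Points $x\ll y$ are joined by a maximizing geodesic, no interior point of which is conjugate to an endpoint. Timelike geodesics are injective and leave the compact, causally convex set $J^+(x^-)\cap J^-(x^+)$ for good. The same then holds for nearby geodesics within a uniform time, so that:
\begin{equation}\label{cpt}
\begin{gathered}
\text{if $z_n\to z$ in $\PP U$ and $\gamma_{z_n}(s_n)\in\overline W$, then a subsequence}\\
\text{of $s_n$ converges in the domain of $\gamma_z$.}
\end{gathered}
\end{equation}

All Jacobi fields along $\gamma_z$ are taken orthogonal to $\dot\gamma_z$. We identify $J$ with the flow-invariant tangent vector of $\PP M$ whose horizontal and vertical parts are $(J,\dot J)$. The symplectic form $\dot J\cdot Y-J\cdot\dot Y$ is constant along $\gamma_z$, and
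\[
L(z,s)=\{J: J(s)=0\}
\]
is a Lagrangian subspace. For a Lagrangian subspace $L$, we call $s$ a \emph{focal time} if $L\cap L(z,s)\ne0$, and a \emph{total focal time} if $L=L(z,s)$. Focal times are isolated, since $g$ is positive definite on $\dot\gamma_z^\perp$.

\subsection{Wave packets}
Let $\lambda\to\infty$. A family of sections over $M$ is \emph{negligible} if it is $O(\lambda^{-\infty})$ in $C^\infty(M)$. A family $v$ with supports in a fixed compact set is a \emph{packet of order $m$ at $(w,\xi)\in T^*M\setminus0$} if, in coordinates centred at $w$ and up to a negligible family,
\[
v(x)=\lambda^{m+1}e^{i\lambda\xi\cdot x}\beta_\lambda(\sqrt\lambda\,x),\qquad\text{with $\beta_\lambda$ bounded in the Schwartz space.}
\]
This notion is independent of the coordinates. For packets of order $m$ we write $v\simeq\tilde v$ if $v-\tilde v$ has order $m-\frac12$. We need three standard properties of such coherent states, cf.\ \cite{CR}. They follow from Taylor's formula, since $v$ is concentrated within $O(\lambda^{-1/2})$ of $w$ and $\hat v$ within $O(\lambda^{1/2})$ of $\lambda\xi$.

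\begin{enumerate}
\item[(W1)] $\|v\|_{H^k}=O(\lambda^{m+k})$ for all $k\in\mathbb Z$.
\item[(W2)] Let $Q$ be a properly supported classical pseudodifferential operator of order $k$ with principal symbol $\sigma_Q$. Then $Qv$ is a packet of order $m+k$, and $Qv\simeq\lambda^k\sigma_Q(w,\xi)v$. If $Q$ is smoothing microlocally near $(w,\xi)$, then $Qv$ is negligible.
\item[(W3)] If $\tilde v$ is a packet at a point other than $(w,-\xi)$, then $\langle v,\tilde v\rangle=O(\lambda^{-\infty})$.
\end{enumerate}

\section{The Einstein--Vlasov Kinetic Model}\label{s:model}

\subsection{The reduced system}
Put
\[
\mathcal Sf=\int_{\PP_xM}f\,\big(p\otimes p+\tfrac12g\big)\,dp .
\]
The Einstein equation in \eqref{EV} then reads $\Ric(g)=\Lambda g+\mathcal Sf$. For $g'=g+h$ close to $g$, the map $b=(1+g^{-1}h)^{-1/2}$ is an isometry from $(T_xM,g)$ to $(T_xM,g')$, cf.\ \cite{BG}. We use it to identify the two mass shells. Thus we write $f'\circ b=f+u$ and $F'\circ b=F$, and we let $\XX_h$ be the pullback by $b$ of the geodesic vector field of $g'$. Note that $F'$ is conservative for $g'$ exactly when $F$ is conservative for $g$.

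With the gauge vector $Y^\sigma=g'^{\alpha\beta}(\Gamma'^\sigma_{\alpha\beta}-\Gamma^\sigma_{\alpha\beta})$, the reduced system is
\begin{equation}\label{red}
\Ric(g')-\tfrac12\operatorname{Lie}_Yg'=\Lambda g'+\big(\mathcal S(f+u)\big)(b^{-1}\cdot,b^{-1}\cdot),\qquad \XX_h(f+u)=F .
\end{equation}
Its linearization at $(h,u)=0$ is
\begin{equation}\label{lin}
\mathcal Lh=\mathcal Su,\qquad \XX u=F+\mathcal A_fh .
\end{equation}
Here $\mathcal L$ is a wave operator with principal symbol $\frac12\xi\cdot\xi$. Since $\mathcal Sf=\Ric(g)-\Lambda g$, it depends only on $g$ and $\Lambda$.

To find $\mathcal A_f$, consider a $g'$-geodesic with velocity $bp$. To first order in $h$ we have $b=1-\frac12g^{-1}h$, and hence
\[
\dot x^\sigma=p^\sigma-\tfrac12h^\sigma_\alpha p^\alpha,\qquad
(\nabla_sp)_\sigma=\tfrac12(\nabla_\sigma h_{\alpha\beta}-\nabla_\alpha h_{\beta\sigma})p^\alpha p^\beta .
\]
Therefore
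\[
\mathcal A_fh=\tfrac12(\nabla_\alpha h_{\beta\sigma}-\nabla_\sigma h_{\alpha\beta})p^\alpha p^\beta(\nv f)^\sigma+\tfrac12h^\sigma_\alpha p^\alpha\nabla_\sigma^{\mathrm h}f .
\]
For fixed $p$ this is a first order operator in $x$, with principal symbol
\begin{equation}\label{symA}
H\mapsto\tfrac i2\big((\xi\cdot p)Hp-H(p,p)\xi\big)\cdot\nv f .
\end{equation}

The norms $|\cdot|_k$ in the next theorem are weighted Sobolev norms on $M_T$, defined in Appendix~\ref{s:app}. They control the $C^{k-4}$ norms on compact sets.

\begin{theorem}\label{direct}
Let $K\subset\PP U$ be compact and $k\ge6$. There are $\eps,C>0$ such that, for smooth $F$ supported in $K$ with $\|F\|_{C^k}<\eps$, the system \eqref{red} has a unique small solution $(h_F,u_F)$ on $M_T$ vanishing for $t\le0$. It is supported over $J^+(\pi K)$, and
\[
|(h_F,u_F)|_k\le C\|F\|_{C^k},\qquad |(h_F,u_F)-(h,u)|_{k-1}\le C\|F\|_{C^k}^2,
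\]
where $(h,u)$ solves \eqref{lin} and vanishes for $t\le0$. If $F$ is conservative, then $(g',f',F')$ solves \eqref{EV}.
\end{theorem}

If $f>0$ on $K$, then $f'\ge0$ for small $F$. Indeed, $f'$ is positive on the support of the source and is constant along geodesics elsewhere.

\subsection{The linearized source-to-solution map}
Let $R$ and $E$ be the retarded inverses of $\XX$ and $\mathcal L$, and put
\[
N=N_f=\mathcal SR\mathcal A_f .
\]
Then \eqref{lin} is equivalent to
\begin{equation}\label{lin2}
(\mathcal L-N)h=\mathcal SRF,\qquad u=RF+R\mathcal A_fh .
\end{equation}

\begin{lemma}\label{energy}
The operator $\mathcal L-N$ has a retarded inverse $\EE$, and
\begin{equation}\label{born}
\EE=E+ENE+EN\EE NE .
\end{equation}
Let $K\subset\{t>0\}$ be compact and $k\ge0$. For $v,h$ supported in $J^+(K)$ we have, with norms taken over $M_T$,
\[
\|Ev\|_{H^{k+1}}+\|\EE v\|_{H^{k+1}}\le C\|v\|_{H^k},\qquad \|Nh\|_{H^k}\le C\|h\|_{H^{k+1}} .
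\]
The operators $E$, $N$, $\EE$ are causal: their value at $x$ depends only on the argument in $J^-(x)$.
\end{lemma}

We have placed the proofs of Theorem~\ref{direct} and Lemma~\ref{energy} in Appendix~\ref{s:app}.

Put $\Xi_F=b^{-1}\circ\Psi$, so that $\mathcal M(F)=(F\circ\Xi_F,(f+u_F)\circ\Xi_F)$. This map is obtained from the ordinary differential equation \eqref{obs}, whose coefficients depend on $h_F$ and its first derivatives. In the frame $e_\alpha$, it moves the base point and applies a Lorentz transformation to the fibre. By Theorem~\ref{direct}, if $\eps^{-1}F_\eps\to F$ in $C_c^\infty(\PP U)$, then locally uniformly on $\PP U$
\begin{equation}\label{deriv}
\frac{\mathcal M(F_\eps)-\mathcal M(0)}{\eps}\to(F,\Phi^LF),\qquad \Phi^LF=u+\sum_{i=1}^{10}y_i(x)\alpha_i(x,p).
\end{equation}
Here $(h,u)$ solves \eqref{lin}, and the $\alpha_i$ are the derivatives of $f$ along the four translations and the six Lorentz generators. The $y_i$ come from the linearization of \eqref{obs} and of $b$. They are linear in $h$, and
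\begin{equation}\label{ybound}
\sup|y_i|\le C\|h\|_{C^1(M_T)} .
\end{equation}
We extend $\Phi^L$ linearly to complex sources.

\begin{proof}[Proof that Theorem \ref{linear} implies Theorem \ref{main}]
Let $\mathcal M_1(\eps F)=\mathcal M_2(F_\eps)$. Letting $\eps\to0$ gives $f_1=f_2$ on $\PP U$. The first components of the records give
\[
\eps^{-1}F_\eps\circ\Xi^2_{F_\eps}=F\circ\Xi^1_{\eps F}.
\]
Both maps $\Xi$ tend to the identity in $C^k_{\rm loc}$ for every $k$, and the supports of the sources lie in a fixed compact set. Hence $\eps^{-1}F_\eps\to F$ in $C_c^\infty(\PP U)$. Now \eqref{deriv} gives $\Phi_1^LF=\Phi_2^LF$.
\end{proof}

\section{Microlocal analysis of particle interactions}\label{s:micro}

\subsection{Focusing beams}
Throughout this section, the sign $-$ refers to a source and the sign $+$ to a detector. Let $z_\pm\in\PP U$ be such that $z_+\ne\varphi_s(z_-)$ for all $s\ge0$. Let $J_\pm$ be Jacobi fields along $\gamma_{z_\pm}$ with $J_\pm(0)\neq0$.

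Choose coordinates $(\tau_\pm,Z_\pm)\in\R\times\R^6$ centred at $z_\pm$ in which $\XX=\partial_{\tau_\pm}$, and extend them by the flow. Let $\Theta_\pm$ be the linear function of $Z_\pm$ whose differential at $z_\pm$ is
\begin{equation}\label{dTheta}
d\Theta_\pm(\delta x,\delta p)=\dot J_\pm\cdot\delta x-J_\pm\cdot\delta p .
\end{equation}
Here $\delta x$ and $\delta p$ are the horizontal and vertical parts of a tangent vector. Since the symplectic form is constant, \eqref{dTheta} holds along the whole orbit of $z_\pm$.

Fix $\delta>0$ so small that the segments $\varphi_{[-\delta,\delta]}(z_\pm)$ lie in the original charts in $\PP U$, that $J_\pm\neq0$ on $[-\delta,\delta]$, and that
\begin{equation}\label{disj}
\varphi_{[-\delta,\infty)}(z_-)\cap\varphi_{(-\infty,\delta]}(z_+)=\emptyset .
\end{equation}
Let $\chi\in C^\infty(\R)$ increase from $0$ at $-\delta$ to $1$ at $\delta$ and be constant outside $[-\delta,\delta]$. Let $a\in C_c^\infty(\R^6)$ satisfy $a\ge0$ and $a(0)>0$. We define
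\[
F_\pm=\chi'(\tau_\pm)\,a(\sqrt\lambda Z_\pm)\,e^{\mp i\lambda\Theta_\pm}.
\]
These functions are constructed from $g|_U$ and the initial data of $J_\pm$ alone. They generate the beams
\[
B_-=RF_-=\chi(\tau_-)a(\sqrt\lambda Z_-)e^{i\lambda\Theta_-},\qquad
B_+=R^tF_+=(1-\chi(\tau_+))a(\sqrt\lambda Z_+)e^{-i\lambda\Theta_+}.
\]

A \emph{focus} of $B_\pm$ is a triple $(w,p,\xi)=(\gamma_{z_\pm}(s),\dot\gamma_{z_\pm}(s),\dot J_\pm(s))$ with $J_\pm(s)=0$ and $\mp s>0$. Here $\xi\ne0$ and $\xi\perp p$, so $\xi$ is spacelike. For each focus we put
\[
\rho_w^\pm=\kappa_w\int B_\pm\,dp,
\]
where $\kappa_w$ is a cutoff with small support that equals $1$ near $w$. We call $w$ a \emph{common focus} if $(w,p,\xi)$ is a focus of $B_-$ and $(w,q,\xi)$ is a focus of $B_+$, with the same $\xi$. In that case $p\ne q$ by \eqref{disj}.

\begin{lemma}\label{avg}
Let $\alpha\in C^\infty(\PP M)$ and $\kappa\in C_c^\infty(W)$.
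\begin{enumerate}
\item The averages $\int\alpha F_\pm\,dp$ are negligible.
\item The average $\kappa\int\alpha B_\pm\,dp$ is a finite sum of packets of order $-\frac52$. There is one at $(w,\mp\xi)$ for each focus $(w,p,\xi)$ over $\supp\kappa$, and it is $\simeq\kappa(w)\alpha(w,p)\rho_w^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the sign $-$ and omit it. By \eqref{dTheta}, the fibre derivative of $\Theta$ on the orbit is $-J$. Where $J\neq0$ we integrate by parts in $p$. Each step gains $\lambda^{-1}$ from the phase and loses $\lambda^{1/2}$ from the amplitude. This proves (1), and it shows that the average in (2) is negligible away from the foci.

Near a focus, take coordinates $(x,p)\in\R^4\times\R^3$ centred at it. Then $\Theta=\xi\cdot x+O(|x|^2+|p|^2)$. The zero of $J$ is simple, and $B$ is supported within $O(\lambda^{-1/2})$ of the orbit. Hence on $\supp B$
\[
|p|\le C(|x|+\lambda^{-1/2}),\qquad |\partial_p\Theta|\ge c|x|-C\lambda^{-1/2}.
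\]
Put $Y=\sqrt\lambda x$, $\eta=\sqrt\lambda p$ and $\psi=\lambda(\Theta-\xi\cdot x)$. The average becomes
\[
\lambda^{-3/2}e^{i\lambda\xi\cdot x}\int A_\lambda(Y,\eta)e^{i\psi}\,d\eta .
\]
All derivatives of $A_\lambda$ are bounded, and its support in $\eta$ has bounded diameter. On this support $|d\psi|\le C(1+|Y|)$ and $|\partial_\eta\psi|\ge c|Y|-C$, while the higher derivatives of $\psi$ are bounded. Integration by parts in $\eta$ shows that the integral is bounded in the Schwartz space of $Y$. Thus we have a packet of order $-\frac52$.

If $\kappa\alpha$ vanishes at the focus, then $A_\lambda$ and its derivatives gain a factor $\lambda^{-1/2}(1+|Y|)$. This gives the last claim.
\end{proof}

\begin{lemma}\label{overlap}
For every smooth function $\beta(x,p,q)$,
\[
\iiint\beta(x,p,q)B_-(x,p)B_+(x,q)\,dp\,dq\,dx=\lambda^{-5}\Big(\sum_w\beta(w,p,q)I_w+o(1)\Big).
\]
The sum runs over the common foci, and the numbers $I_w$ do not depend on $\beta$. If $\supp a$ is small enough, then $\operatorname{Re}I_w>0$ for all $w$.
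\end{lemma}

\begin{proof}
By \eqref{disj}, the two half-geodesics cross at finitely many triples $(w,p,q)$, and $p\ne q$ at each of them. At such a triple, consider the map $(x,p,q)\mapsto(Z_-(x,p),Z_+(x,q))$. A vector in the kernel of its differential $(D_-,D_+)$ has $\delta x$ parallel to both $p$ and $q$, and so it vanishes. Hence the integrand is supported within $O(\lambda^{-1/2})$ of these triples in a $10$-dimensional manifold.

By \eqref{dTheta}, a triple is a critical point of $\Theta_--\Theta_+$ exactly when it is a common focus. The other triples contribute $O(\lambda^{-\infty})$. At a common focus, rescaling by $\sqrt\lambda$ gives the formula with
\[
I_w=c_w\int_{\R^{10}}a(D_-Y)\,a(D_+Y)\,e^{iQ_w(Y)}\,dY,\qquad c_w>0,
\]
where $Q_w$ is the quadratic part of $\Theta_--\Theta_+$. If $\supp a$ is small, then $|Q_w|\le1$ on the support of the integrand, and $\operatorname{Re}I_w>0$.
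\end{proof}

In particular, $\langle\rho_w^-,\rho_w^+\rangle=\lambda^{-5}(I_w+o(1))$ at a common focus. We always take $\supp a$ small in the above sense.

\subsection{The gravitational interaction of two beams}
The functions $1,v^0,\dots,v^3$ are linearly independent on the unit hyperboloid. Choose compactly supported smooth functions dual to them, and use these to subtract from $F_-$ its five moments \eqref{cons}. We obtain a conservative source $\tilde F_-\in C_c^\infty(\PP U)$. By Lemma~\ref{avg}(1), $\tilde F_--F_-$ is $O(\lambda^{-\infty})$ in $C^\infty$ and has support in a fixed compact set. The quantity that we measure is
\[
m(\lambda)=\langle\Phi^L\tilde F_-,F_+\rangle .
\]
Since $\XX f=0$, the number $df(J_+)$ is constant along the orbit of $z_+$. At each focus $(w,q,\xi)$ of $B_+$ it equals $\xi\cdot\nv f(w,q)$.

\begin{proposition}\label{signal}
As $\lambda\to\infty$,
\[
m(\lambda)=-i\lambda^{-6}\,df(J_+)\sum_w\frac{(p\cdot q)^2-\frac12}{\xi\cdot\xi}\,I_w+o(\lambda^{-6}),
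\]
where the sum runs over the common foci. If there is a common focus and $df(J_+)\neq0$, then $\lambda^6m(\lambda)$ has a nonzero limit.
\end{proposition}

\begin{proof}
By Lemma~\ref{energy}, replacing $\tilde F_-$ with $F_-$ in \eqref{lin2} changes $m$ by $O(\lambda^{-\infty})$, and $\|h\|_{C^1}$ grows at most polynomially in $\lambda$. By \eqref{ybound} and Lemma~\ref{avg}(1), the terms $y_i\alpha_i$ in \eqref{deriv} also contribute $O(\lambda^{-\infty})$. The ballistic term $\langle RF_-,F_+\rangle$ vanishes for large $\lambda$ by \eqref{disj}.

Let $K_\pm\subset U$ be compact sets containing $\pi(\supp F_\pm)$ for large $\lambda$. Choose $\kappa\in C_c^\infty(W)$ equal to $1$ near $J^+(K_-)\cap J^-(K_+)$, and put
\[
j_-=\kappa\,\mathcal SB_-,\qquad j_+=\kappa\,\mathcal A_f^tB_+,\qquad h_-=Ej_-,\qquad h_+=E^tj_+ .
\]
By \eqref{lin2}, \eqref{born} and causality,
\begin{equation}\label{expand}
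m(\lambda)=\langle h_-,j_+\rangle+\langle Nh_-,h_+\rangle+\langle N\EE Nh_-,h_+\rangle+O(\lambda^{-\infty}).
\end{equation}

By Lemma~\ref{avg} and (W2), $j_-$ and $j_+$ are sums of packets of orders $-\frac52$ and $-\frac32$. Using \eqref{symA} and $\xi\cdot q=0$, their parts at the foci are
\begin{equation}\label{jpm}
j_-^w\simeq\kappa(w)\big(p\otimes p+\tfrac12g\big)\rho_w^-,\qquad
j_+^w\simeq-\tfrac{i\lambda}2\,\kappa(w)\,df(J_+)\,(q\otimes q)\,\rho_w^+ .
\end{equation}
The operator $\mathcal L$ is elliptic at the spacelike covector $\xi$. Let $Q$ be a microlocal parametrix there with compactly supported kernel. Then $\mathcal LQj_-^w-j_-^w$ is negligible, and hence so is $Qj_-^w-Ej_-^w$ by Lemma~\ref{energy}. The same argument applies to $E^t$. Thus, up to negligible families, $h_-$ and $h_+$ are sums of packets of orders $-\frac92$ and $-\frac72$, with
\begin{equation}\label{hpm}
h_\pm^w\simeq\frac{2}{\lambda^2\,\xi\cdot\xi}\,j_\pm^w .
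\end{equation}

By Lemma~\ref{energy} and (W1), the second and third terms in \eqref{expand} are bounded by $C\|h_-\|_{H^1}\|h_+\|_{L^2}=O(\lambda^{-7})$. By (W3), only the common foci contribute to the first term, and $\kappa=1$ there. Since $(p\otimes p+\frac12g)(q,q)=(p\cdot q)^2-\frac12$, the formula follows from \eqref{jpm}, \eqref{hpm} and Lemma~\ref{overlap}. Finally, $(p\cdot q)^2\ge1$, so every term of the sum has positive real part.
\end{proof}

\subsection{The response of the background gas}

\begin{lemma}\label{psido}
Let $O$ be a causally convex open set with compact closure in a convex normal neighbourhood, and let $\sigma\in C_c^\infty(O)$. For any rapidly decreasing $f$, the operator $\sigma N_f\sigma$ is a classical pseudodifferential operator of order $0$. Where $\sigma=1$ and $\xi$ is spacelike, its principal symbol is
\begin{equation}\label{symN}
n_f(x,\xi)H=\frac12\int_{\PP_xM}\big(p\otimes p+\tfrac12g\big)\frac{\big((\xi\cdot p)Hp-H(p,p)\xi\big)\cdot\nv f}{\xi\cdot p-i0}\,dp .
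\end{equation}
\end{lemma}

\begin{proof}
In a local frame, the operator is a finite sum of operators
\[
v\mapsto\int_{\PP_xM}\int_0^\infty\alpha(x,p)\,\beta(\varphi_{-s}(x,p))\,v(\gamma_{(x,p)}(-s))\,ds\,dp,
\]
applied to the components of $\sigma h$ and their first derivatives. Here $\alpha$ is polynomial in $p$ and $\beta$ is rapidly decreasing. By causal convexity, only geodesic segments contained in $O$ contribute.

Put $y=sp$, so that $dy=s^3ds\,dp$. Write $y=r\vartheta$ in Euclidean polar coordinates, and let $|\vartheta|=\sqrt{-\vartheta\cdot\vartheta}$. The integral becomes $\int r^{-3}A(x,r,\vartheta)\,v(\exp_x(-y))\,dy$, where
\[
A=|\vartheta|^{-3}\,\alpha\big(x,\vartheta/|\vartheta|\big)\,\beta\big(\gamma_{(x,\vartheta)}(-r),\dot\gamma_{(x,\vartheta)}(-r)/|\vartheta|\big)
\]
if $\vartheta$ is future timelike, and $A=0$ otherwise. Since $\beta$ decreases rapidly, $A$ is smooth across the light cone, for $r\ge0$.

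The kernel is therefore smooth off the diagonal and has an expansion in smooth homogeneous terms of degrees $-3,-2,\dots$. Such a kernel defines a classical operator of order $-1$, whose principal symbol is the Fourier transform of the leading term \cite[Chapter 7]{Tay}. Here this symbol is
\[
\int\!\!\int_0^\infty\alpha\beta\,e^{-is\xi\cdot p}\,ds\,dp=\int\frac{\alpha\beta}{i(\xi\cdot p-i0)}\,dp .
\]
Combining this with \eqref{symA} gives \eqref{symN}.
\end{proof}

\section{Proof of Theorem \ref{linear}}\label{s:proof}

\subsection{The measurements determine the broken geodesic relation}
We use the index $j$ for objects on $M_j$, and define
\[
\BB_j=\{(z_-,z_+)\in\PP U\times\PP U:\ \gamma^j_{z_-}(s_-)=\gamma^j_{z_+}(-s_+)\text{ for some }s_\pm\ge0\}.
\]
The intersection points lie in $J^+(U)\cap J^-(U)\subset W_j$. By \eqref{cpt}, $\BB_j$ is closed in $\PP U\times\PP U$.

Condition \eqref{ND} has the following consequence:
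\begin{equation}\label{ND2}
\nv f_j\neq0\text{ on a dense subset of the flowout of $\PP U$.}
\end{equation}
Indeed, suppose that $\nv f_j=0$ on an open part of the flowout. Then $f_j$ is locally a function of $x$, and $\XX f_j=0$ forces $df_j=0$ there. Transporting this to $\PP U$, where $f_1=f_2$, contradicts \eqref{ND}.

\begin{proposition}\label{relation}
Under the assumptions of Theorem~\ref{linear}, $\BB_1=\BB_2$.
\end{proposition}

\begin{proof}
An element of $\BB_1$ has the form $z_-=\varphi_{-s_-}(w,p)$, $z_+=\varphi_{s_+}(w,q)$. Perturb first $(w,q)$, then $p$, and then $s_\pm$. By \eqref{ND2}, we see that the following conditions hold for a dense subset of $\BB_1$:
\begin{itemize}
\item $\nv f_1(w,q)\ne0$ and $p\notin\operatorname{span}\{q,\nv f_1(w,q)\}$;
\item $s_\pm>0$, and the points $\pi z_\pm$ are not conjugate to $w$ along $\gamma_{z_\pm}$.
\end{itemize}
For such a pair there is $\xi\perp p,q$ with $\xi\cdot\nv f_1(w,q)\ne0$. Let $J_\pm$ be the Jacobi fields that vanish at $w$ and have derivative $\xi$ there. Then $J_\pm(0)\ne0$, and $w$ is a common focus on $M_1$. By Proposition~\ref{signal}, $\lambda^6m_1(\lambda)$ has a nonzero limit.

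Suppose that $(z_-,z_+)\notin\BB_2$. For small $\delta$, Proposition~\ref{signal} also applies on $M_2$, with the same $\tilde F_-$ and $F_+$. There are no common foci on $M_2$, so $\lambda^6m_2(\lambda)\to0$. This contradicts $m_1=m_2$.

Since $\BB_2$ is closed, we obtain $\BB_1\subset\BB_2$. The reverse inclusion follows by symmetry.
\end{proof}

\subsection{Determination of the metric}
The next result is purely geometric. Following the idea of the light observation sets of \cite{KLU}, we label a point by the part of $U$ that lies in its future.

\begin{theorem}\label{geom}
Let $(M_j,g_j)$, $j=1,2$, be globally hyperbolic with a common laboratory. If $\BB_1=\BB_2$, then there is an isometry $\II:W_1\to W_2$ equal to the identity on $U$.
\end{theorem}

\begin{lemma}\label{inj}
If $w\in W$, $w'\in M$ and $I^+(w)\cap U=I^+(w')\cap U$, then $w=w'$.
\end{lemma}

\begin{proof}
Let $\Sigma=\partial I^+(w)\cap U=\partial I^+(w')\cap U$. The curve $\mu((s^-,s^+))$ starts outside $I^+(w)$ and ends inside it. Hence $\Sigma$ is a nonempty topological hypersurface.

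Pick $y\in\Sigma\setminus\{w,w'\}$, and let $\eta$ be an inextendible null geodesic passing from $w$ to $y$. A point $y_1$ of $\eta$ just before $y$ lies in $\Sigma\subset J^+(w')$. Since $y\notin I^+(w')$, a causal curve from $w'$ to $y_1$, continued along $\eta$ to $y$, is a null pregeodesic. Thus $w'$ lies on $\eta$.

Suppose that $w'$ precedes $w$ on $\eta$, and take $\tilde y\in\Sigma$ off $\eta$. The causal curve from $w'$ through $w$ to $\tilde y$ is not a null pregeodesic. So $\tilde y\in I^+(w')$, a contradiction. In the same way, $w$ does not precede $w'$.
\end{proof}

For $z\in\PP U$, we identify Jacobi fields along $\gamma_z^1$ and $\gamma_z^2$ by their initial data.

\begin{lemma}\label{focal}
Assume $\BB_1=\BB_2$ and let $\{i,j\}=\{1,2\}$. Let $z\in\PP U$ and $s>0$ be such that $w=\gamma_z^i(s)\in W_i$ and $L:=L_i(z,s)\ne L(z,0)$. Then $L$ has a positive total focal time on $M_j$. If $r$ is the first one, then $\gamma^j_z(r)\in W_j$ and
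\[
I_i^+(w)\cap U\subset J_j^+(\gamma_z^j(r)).
\]
\end{lemma}

\begin{proof}
For $p\in\PP_wM_i$ near $\dot\gamma_z^i(s)$, put $z(p)=\varphi^i_{-s}(w,p)\in\PP U$. The tangent space of this family at $z$ is $L$. Let $y\in I_i^+(w)\cap U$, and let $z_+$ be the final velocity of a timelike geodesic from $w$ to $y$ in $M_i$. Then $(z(p),z_+)\in\BB_i=\BB_j$ for all these $p$.

From now on we work on $M_j$. Assume that $y$ does not lie on $\gamma_z$. Then $\gamma_z$ and $\gamma_{z_+}$ meet at finitely many points $\gamma_z(r_l)=\gamma_{z_+}(-r_l')$ with $r_l,r_l'\ge0$. At each of them the two velocities span a plane $\Pi_l$.

Let $J\in L$, and choose a curve $z(p_\eps)$ with tangent $J$ at $\eps=0$. For each $\eps$ we have an intersection $\gamma_{z(p_\eps)}(r_\eps)=\gamma_{z_+}(-r'_\eps)$. By \eqref{cpt}, $(r_\eps,r'_\eps)\to(r_l,r_l')$ for some $l$, along a sequence $\eps\to0$. In coordinates,
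\[
\eps J(r_l)+(r_\eps-r_l)\dot\gamma_z+(r'_\eps-r'_l)\dot\gamma_{z_+}=o\big(|\eps|+|r_\eps-r_l|+|r'_\eps-r'_l|\big).
\]
The two velocities are independent, so it follows that $J(r_l)\in\Pi_l$.

A vector space is not a finite union of proper subspaces. Hence there is one $l$ such that $J(r_l)\in\Pi_l$ for all $J\in L$. Since $J\perp\dot\gamma_z$, the map $L\ni J\mapsto J(r_l)$ has rank at most one. In particular $r_l$ is a focal time.

If the rank is one, then $\Pi_l$ is spanned by $\dot\gamma_z(r_l)$ and the range of this map. It is then determined by $L$ and $r_l$, and $y\in\exp_{\gamma_z(r_l)}\Pi_l$. There are only countably many focal times, so such points $y$ form a set of measure zero.

Thus, for almost every $y$ in the nonempty open set $I_i^+(w)\cap U$, there is a total focal time $r_l\ge0$ with $y\in J_j^+(\gamma_z(r_l))$. By assumption $r_l\neq0$. Therefore $r$ exists, $r\le r_l$, and $\gamma_z(r)\in J_j^+(U)\cap J_j^-(U)\subset W_j$. The inclusion follows because $J^+_j(\gamma_z(r))$ is closed.
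\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
We call $(z,s)\in\PP U\times(0,\infty)$ \emph{regular} if $\gamma_z^1(s)\in W_1$ and no point of $\gamma_z^1([0,s))$ is conjugate to $\gamma^1_z(s)$. The regular pairs form an open set. Every $w\in W_1$ equals $\gamma_z^1(s)$ for a regular pair. To see this, join a point of $\mu\cap U$ to $w$ by a maximizing timelike geodesic, and move the initial point slightly forward.

\emph{Step 1: construction of $\II$.} Let $(z,s)$ be regular, $w=\gamma^1_z(s)$ and $L=L_1(z,s)$. Let $r=r(z,s)$ be the first positive total focal time of $L$ on $M_2$, and put $w'=\gamma_z^2(r)\in W_2$. Lemma~\ref{focal} gives $I_1^+(w)\cap U\subset J_2^+(w')$.

Now $L=L_2(z,r)$, and the first positive total focal time of $L$ on $M_1$ is $s$. So Lemma~\ref{focal} also gives $I_2^+(w')\cap U\subset J_1^+(w)$. Taking interiors,
\begin{equation}\label{label}
I_1^+(w)\cap U=I_2^+(w')\cap U .
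\end{equation}
By Lemma~\ref{inj}, $w'$ depends only on $w$, and we set $\II(w)=w'$. By symmetry, $\II:W_1\to W_2$ is a bijection. We have
\begin{equation}\label{geod}
\II(\gamma^1_z(s))=\gamma_z^2(r(z,s))\qquad\text{for all regular }(z,s).
\end{equation}
For short segments contained in $U$ we have $r=s$, so $\II$ is the identity on $U$.

\emph{Step 2: smoothness.} Let $w_n\to w$ in $W_1$, and let $w''$ be a limit point of $\II(w_n)$ in the compact set $\overline W_2$. The relation $\ll$ is open and the causal relation is closed. Hence \eqref{label} passes to the limit, and $w''=\II(w)$ by Lemma~\ref{inj}. So $\II$ is continuous. By \eqref{cpt}, \eqref{geod} and the injectivity of geodesics, $r$ is continuous as well.

Fix a regular pair $(z_0,s_0)$. For $w$ near $\gamma^1_{z_0}(s_0)$, choose two unit vectors $p(w)\neq\tilde p(w)$ at $w$, smooth in $w$ and close to $\varphi^1_{s_0}(z_0)$. Put $z(w)=\varphi^1_{-s_0}(p(w))$ and $\tilde z(w)=\varphi^1_{-s_0}(\tilde p(w))$. Then
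\[
\II(w)=\gamma^2_{z(w)}(r(w))=\gamma^2_{\tilde z(w)}(\tilde r(w))
\]
with continuous functions $r,\tilde r$ that are close to each other. The two velocities at $\II(w)$ differ. Otherwise $z(w)$ and $\tilde z(w)$ would lie on one short orbit segment in $\PP U$, which is impossible because $p(w)\ne\tilde p(w)$. The implicit function theorem now shows that $r$ and $\tilde r$ are smooth. Hence $\II$ is smooth, and so is $r(z,s)$ by \eqref{geod}.

\emph{Step 3: $\II$ is an isometry.} Vary a regular pair $(z,s)$, with $z=(y,v)$, keeping $w=\gamma_z^1(s)$ fixed. Then $\II(w)$ is also fixed. The first variation formula for length, applied on $M_1$ and on $M_2$, gives $\delta s=v\cdot\delta y=\delta r$. Since $(z,s)\mapsto w$ is a submersion, we can locally write $r(z,s)=s+S(w)$ with a smooth function $S$.

Differentiating \eqref{geod} in $s$ gives $d\II(p)=(1+dS(p))\dot\gamma_z^2$, where $p=\dot\gamma^1_z(s)$. Hence
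\[
-\II^*g_2(p,p)=(1+dS(p))^2
\]
for $p$ in an open subset of $\PP_wM_1$. By homogeneity, on an open cone,
\[
2\sqrt{-g_1(p,p)}\;dS(p)=g_1(p,p)-\II^*g_2(p,p)-dS(p)^2 .
\]
Squaring gives an identity of polynomials. Unless both sides vanish, the irreducible polynomial $g_1(p,p)$ has odd multiplicity on the left and even multiplicity on the right. Thus $dS=0$ and $\II^*g_2=g_1$ at $w$.
\end{proof}

\subsection{Determination of the distribution function}
By Proposition~\ref{relation} and Theorem~\ref{geom}, we may identify $(W_1,g_1)$ and $(W_2,g_2)$ with a single $(W,g)$. Put $\phi=f_1-f_2$. The Einstein equations give
\begin{equation}\label{Tzero}
\int_{\PP_xW}\phi\,p\otimes p\,dp=0 .
\end{equation}
The Vlasov equation gives $\phi=0$ on all orbits in $\PP W$ that meet $\PP U$. The following proposition completes the proof of Theorem~\ref{linear}.

\begin{proposition}
We have $\phi=0$ on $\PP W$.
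\end{proposition}

\begin{proof}
\emph{Step 1: choice of beams.} Let $\Omega_\pm$ be the set of $(w,p)\in\PP W$ whose geodesic reaches $U$ at some positive ($+$) or negative ($-$) time, with no point conjugate to $w$ up to and including that time. As in the proof of Theorem~\ref{geom}, these sets are open and project onto $W$.

By \eqref{ND2}, for $w$ in a dense subset of $W$ there is $(w,q_*)\in\Omega_+$ with $\nv f_1(w,q_*)\ne0$. It suffices to prove that $\phi(w,\cdot)=0$ for such $w$. Choose $(w,p_*)\in\Omega_-$ with $p_*\notin\operatorname{span}\{q_*,\nv f_1(w,q_*)\}$. Then choose a unit vector $\xi_*\perp p_*,q_*$ with $\xi_*\cdot\nv f_1(w,q_*)\neq0$.

Let $\xi$ be a unit vector near $\xi_*$, and let $p_0,q_0\in\PP_wW\cap\xi^\perp$ be near $p_*,q_*$. Construct beams through $(w,p_0)$ and $(w,q_0)$ with a common focus $(w,\xi)$, as in Proposition~\ref{relation}. By the definition of $\Omega_\pm$, all other foci of $B_-$ lie in $I^+(w)$, and all other foci of $B_+$ lie in $I^-(w)$.

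\emph{Step 2: the symbol of $N_\phi$.} The set $W$ is causally convex, so in $W$ the operators $R$, $E$ and $\mathcal S$ are the same for both backgrounds. The same is true of $j_\pm$ and $h_\pm$, because $f_1=f_2$ near $\supp B_+$. Write $N_j=N_{f_j}$, so that $N_1-N_2=N_\phi$. Subtracting the two identities \eqref{expand} gives
\begin{equation}\label{diff}
\langle N_\phi h_-,h_+\rangle+\langle N_1\EE_1N_1h_-,h_+\rangle-\langle N_2\EE_2N_2h_-,h_+\rangle=O(\lambda^{-\infty}).
\end{equation}

Up to negligible errors, each packet in $h_\pm$ can be cut off to an arbitrarily small neighbourhood of its focus. A focus of $B_-$ lies in the causal past of a focus of $B_+$ only if both are $w$. All the operators in \eqref{diff} are causal, so we may replace $h_\pm$ by $h_\pm^w$.

We may assume that these two packets are supported in a small causally convex neighbourhood $O'$ of $w$. Take $O\supset\overline{O'}$ and $\sigma$ as in Lemma~\ref{psido}, with $\sigma=1$ on $O'$. By causality again, we may replace each operator $N$ in \eqref{diff} by $\sigma N\sigma$, which has order $0$. By Lemma~\ref{energy} and (W1), the last two terms on the left of \eqref{diff} are then bounded by
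\[
C\|h_-^w\|_{L^2}\|h_+^w\|_{H^{-1}}=O(\lambda^{-9}).
\]
By (W2), \eqref{jpm}, \eqref{hpm} and Lemma~\ref{overlap}, the first term equals
\[
-2i\lambda^{-8}\,df_1(J_+)\,I_w\,\Big(n_\phi(w,\xi)\big(p_0\otimes p_0+\tfrac12g\big)\Big)(q_0,q_0)+o(\lambda^{-8}).
\]
Since $df_1(J_+)I_w\ne0$, we conclude that
\begin{equation}\label{nzero}
\Big(n_\phi(w,\xi)\big(p_0\otimes p_0+\tfrac12g\big)\Big)(q_0,q_0)=0 .
\end{equation}

\emph{Step 3: choice of polarization.} Fix $\xi$. As $p_0$ ranges over an open subset of $\PP_wW\cap\xi^\perp$, the tensors $p_0\otimes p_0$ span the symmetric $2$-tensors over $\xi^\perp$. The same holds for $q_0$. Also, $p_0\otimes p_0+\frac12g$ is the image of $p_0\otimes p_0$ under the linear map $H\mapsto H-\frac12(\operatorname{tr}H)g$.

In \eqref{nzero} we may therefore replace both $p_0\otimes p_0$ and $q_0\otimes q_0$ by $g-\xi\otimes\xi$. That is, we contract \eqref{symN} with $g-\xi\otimes\xi$ and take $H=-\frac12g-\xi\otimes\xi$.

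Put $\ell(p)=\xi\cdot p$. On the hyperboloid $\PP_wW$ we have
\[
\nv\ell=\xi+\ell p,\qquad|\nv\ell|^2=1+\ell^2,\qquad\Delta\ell=3\ell .
\]
For our $H$ we get $\ell Hp-H(p,p)\xi=-\frac12\nv\ell$. The contraction of $p\otimes p+\frac12g$ with $g-\xi\otimes\xi$ is $\frac12-\ell^2$. Integrating by parts,
\[
0=\int\Big(\frac1{2(\ell-i0)}-\ell\Big)\nv\ell\cdot\nv\phi\,dp
=\int\phi\,\Big(\frac1{2(\ell-i0)^2}+4\ell^2\Big)dp .
\]
The term with $\ell^2$ vanishes by \eqref{Tzero}. By homogeneity,
\begin{equation}\label{cauchy}
\int_{\PP_wW}\frac{\phi(w,p)}{(\xi\cdot p-i0)^2}\,dp=0\qquad\text{for all $\xi$ in an open cone.}
\end{equation}

\emph{Step 4: analytic continuation.} Define $\Upsilon$ on $T_wW$ by $\Upsilon(sp)=s^{-2}\phi(w,p)$ for $s>0$ and $p\in\PP_wW$, and by $\Upsilon=0$ elsewhere. This function is smooth away from the origin and homogeneous of degree $-2$. So it is a tempered distribution supported in the closed future cone. For spacelike $\xi$,
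\[
\hat\Upsilon(\xi)=\int\phi(w,p)\int_0^\infty se^{-is\xi\cdot p}\,ds\,dp=-\int\frac{\phi(w,p)}{(\xi\cdot p-i0)^2}\,dp .
\]
The Fourier transform of a tempered distribution supported in this cone is the boundary value of a holomorphic function in a tube over an open cone. If such a boundary value vanishes on an open set, then the function vanishes identically \cite[Section 7.4 and Theorem 3.1.15]{Hor}. By \eqref{cauchy}, $\Upsilon=0$, and so $\phi(w,\cdot)=0$.
\end{proof}

\begin{remark}[Invisible matter]
Suppose that $f=f^{\rm vis}+f^{\rm dark}$ is a sum of two collisionless populations, and that the observers can stir and count only the first. In the argument above, this replaces $f$ by $f^{\rm vis}$ in $j_+$ and in \eqref{deriv}, while $N=N_f$ is unchanged. Hence, if $f^{\rm vis}$ satisfies \eqref{ND}, the measurements still determine $g$ and the total distribution $f$ over $W$.
\end{remark}

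\section{Proof of Theorem \ref{rte}}\label{s:rte}

Let $\mathcal K$ be the integral operator in \eqref{RTE}. Let $R_\nu$ and $\tilde R$ be the retarded inverses of $\XX+\nu$ and $\XX+\nu-\mathcal K$. Over compact subsets of $M$, the operator $\mathcal K$ is bounded on $L^2$. The $L^2$ energy estimate and a Volterra iteration show that $R_\nu$ and $\tilde R$ exist and are bounded on $L^2(\PP M_T)$, for data supported over $J^+(\overline W)$.

We use the functions $F_\pm$ of Section~\ref{s:micro}. The beams $R_\nu F_-$ and $R_\nu^tF_+$ have the same form as $B_\pm$. The only change is that $\chi$ and $1-\chi$ are replaced by smooth functions of $(\tau_\pm,Z_\pm)$ that are positive at the foci. Lemmas~\ref{avg} and~\ref{overlap} hold for these beams with the same proofs.

Put $v_-=\kappa\mathcal KR_\nu F_-$ and $v_+=\kappa\mathcal K^tR_\nu^tF_+$, with $\kappa$ as in Proposition~\ref{signal}. The ballistic term vanishes for large $\lambda$, so the measured quantity is
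\[
\langle\tilde RF_-,F_+\rangle=\langle\mathcal KR_\nu F_-,R_\nu^tF_+\rangle+\langle\tilde Rv_-,v_+\rangle .
\]
By Lemma~\ref{overlap}, the first term on the right is $\lambda^{-5}\big(\sum_wk(w,q,p)I_w+o(1)\big)$. We claim that the second is $o(\lambda^{-5})$. This is an elementary case of velocity averaging \cite{GLPS}.

Apply Lemma~\ref{avg} with the remaining momentum variable as a parameter. It gives $\|v_\pm\|_{L^2}=O(\lambda^{-5/2})$. It also shows that, in local frames,
\[
v_+=\sum_w\psi_w(p)\rho_w^+(x)+O_{L^2}(\lambda^{-3}),\qquad\psi_w\in L^2 .
\]
The function $\tilde u=\tilde Rv_-$ is $O(\lambda^{-5/2})$ in $L^2$. By the equation, $\XX\tilde u$ is $O(\lambda^{-5/2})$ in $L^2_{\rm loc}$.

Fix $\eps>0$ and a focus $(w,q,\xi)$ of the detector beam. Approximate $\psi_w$ in $L^2$, within $\eps$, by a smooth compactly supported $\psi$ that vanishes near $\{\xi\cdot p=0\}$. This changes $\langle\tilde u,v_+\rangle$ by at most $C\eps\lambda^{-5}$. By (W2), with the frame components of $\xi$ held constant,
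\[
\psi\rho_w^+=\XX\Big(\frac{i\psi\rho_w^+}{\lambda\,\xi\cdot p}\Big)+O_{L^2}(\lambda^{-3}).
\]
Integration by parts gives $\langle\tilde u,\psi\rho_w^+\rangle=O(\lambda^{-11/2})$. Since $\eps$ is arbitrary, the claim follows.

As $k>0$ and $\operatorname{Re}I_w>0$, the limit of $\lambda^5\langle\tilde RF_-,F_+\rangle$ is nonzero exactly when there is a common focus. We now repeat the proof of Proposition~\ref{relation}, with $p\neq q$ and any nonzero $\xi\perp p,q$. This gives $\BB_1=\BB_2$, and Theorem~\ref{geom} completes the proof. \qed

\appendix

\section{Existence theorems for the Einstein--Vlasov system}\label{s:app}

The argument is the classical one for the Cauchy problem \cite{CB,Rin}, applied to small perturbations with a source.

Let $K\subset\{t>0\}$ be compact and put $\mathcal C=J^+(K)$. Then $\mathcal C\cap\{t\le T\}$ is compact. Cover it by finitely many charts in which $t$ is a coordinate, with orthonormal frames. Write $p=\langle v\rangle e_0+v^ie_i$, where $\langle v\rangle=\sqrt{1+|v|^2}$. Let $\Gamma$ stand for any of the vector fields $\partial_{x^\alpha}$, including $\partial_t$, and $\langle v\rangle\partial_{v^i}$. Using a partition of unity, define
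\[
\|h(\tau)\|_k=\sum_{|I|\le k}\|\partial^Ih\|_{L^2(t=\tau)},\qquad
\|u(\tau)\|_k=\sum_{|I|\le k}\|\langle v\rangle^4\Gamma^Iu\|_{L^2(t=\tau,\ v\in\R^3)},
\]
and
\[
|(h,u)|_k=\sup_{\tau<T}\big(\|h(\tau)\|_{k+1}+\|u(\tau)\|_k\big).
\]
The Cauchy--Schwarz inequality gives $\|\mathcal Su\|_k\le C\|u\|_k$.

Let $k\ge6$, and let $\bar h$ be supported in $\mathcal C$ with $\sup_\tau\|\bar h\|_{k+1}$ small. Then $t$ is a temporal function for $\bar g=g+\bar h$. Since $\bar g=g$ outside $\mathcal C$, a future-directed $\bar g$-causal curve cannot leave $\mathcal C$. Consider the linear equations
\[
\bar g^{\alpha\beta}\nabla_\alpha\nabla_\beta h=G_1,\qquad\XX_{\bar h}u=G_2,
\]
with $G_1,G_2$ supported over $\mathcal C$. Their solutions vanishing for $t\le0$ are supported over $\mathcal C$, and for $0\le l\le k$
\begin{equation}\label{EE}
\|h(\tau)\|_{l+1}\le C\int_0^\tau\|G_1\|_l\,dt,\qquad \|u(\tau)\|_l\le C\int_0^\tau\|G_2\|_l\,dt .
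\end{equation}

The first inequality is the usual energy estimate. For the second, divide the equation by $\XX_{\bar h}t$, which is comparable to $\langle v\rangle$. The operator becomes $\partial_t+\sum c\,\Gamma$, where the sum omits $\partial_t$. The coefficients $c$ are smooth in $(x,\bar h)$, affine in $\partial\bar h$, and symbols of order $0$ in $v$. So the divergence of this vector field and its action on the logarithm of the weight are bounded.

Commuting with $\Gamma^I$, $|I|\le l$, produces products of $n_1$ derivatives of $c$ with $n_2$ derivatives of $u$, where $n_1,n_2\ge1$ and $n_1+n_2\le l+1$. If $n_1\le k-2$, the first factor is bounded. Otherwise $n_2\le l-2$, and the second factor is bounded in $L^\infty_xL^2_v$ by the Sobolev embedding. Gronwall's inequality now gives \eqref{EE}.

\begin{proof}[Proof of Theorem \ref{direct}]
The system \eqref{red} has the form
\[
(g+h)^{\alpha\beta}\nabla_\alpha\nabla_\beta h=G_1(x,h,\nabla h,\mathcal Su),\qquad \XX_hu=F-(\XX_h-\XX)f,
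\]
with $G_1$ smooth and $G_1(x,0,0,0)=0$. Recall that $f$ is rapidly decreasing. By the Moser estimates, for small $(h,u)$ the right-hand sides are bounded in $\|\cdot\|_k$ by $C(\|F\|_{C^k}+\|h\|_{k+1}+\|u\|_k)$.

Start from $(h_0,u_0)=0$ and iterate, using $(h_n,u_n)$ in the coefficients and in the right-hand sides. All iterates are supported over $J^+(\pi K)$. By \eqref{EE}, the quantities $e_n(\tau)=\|h_n(\tau)\|_{k+1}+\|u_n(\tau)\|_k$ satisfy
\[
e_{n+1}(\tau)\le C\int_0^\tau(\|F\|_{C^k}+e_n)\,dt .
\]
Hence $e_n\le e^{CT}\|F\|_{C^k}$ for all $n$, and the iterates stay small if $F$ is small.

The differences of consecutive iterates, measured with $k-1$ in place of $k$, satisfy $d_{n+1}(\tau)\le C\int_0^\tau d_n\,dt$. So the iteration converges, and the limit inherits the bound in $|\cdot|_k$. The same estimate for differences gives uniqueness.

The difference between $(h_F,u_F)$ and the solution of \eqref{lin} solves \eqref{lin} with sources that are quadratic in $(h_F,u_F)$. These sources are $O(\|F\|_{C^k}^2)$ in $\|\cdot\|_{k-1}$, which gives the second estimate of the theorem.

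Finally, the divergence of the stress-energy tensor of $f'$ is $\int F'p\,dp$, and this vanishes if $F$ is conservative. The contracted Bianchi identity then gives a homogeneous linear wave equation for $Y$. Since $Y=0$ for $t\le0$, we get $Y=0$, and so \eqref{EV} holds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
For $\bar h=0$, the estimates \eqref{EE} hold for all $l\ge0$, and the lower order terms of $\mathcal L$ are absorbed by Gronwall's inequality. Since $\|\mathcal A_fh\|_k\le C\|h\|_{k+1}$, we obtain
\[
\|Ev\|^2_{H^{k+1}(M_\tau)}\le C\int_0^\tau\|v\|_{H^k(M_{\tau'})}^2\,d\tau',\qquad\|Nh\|_{H^k(M_\tau)}\le C\|h\|_{H^{k+1}(M_\tau)} .
\]
Thus $(EN)^n$ has norm at most $(C^n/n!)^{1/2}$ on $H^{k+1}(M_T)$, for a larger constant $C$. The series $\EE=\sum_{n\ge0}(EN)^nE$ therefore converges. It inverts $\mathcal L-N$ and satisfies \eqref{born}. Each term of the series is causal, because $E$ and $R$ are.
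\end{proof}

\end{document}
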